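\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\ba}{\mathbf a}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Curved Kakeya maximal estimates]{Maximal estimates and tangency bounds for curved Kakeya sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the critical exponent of Wolff-type maximal operators over hypersurfaces $y=f_1(x_1)+\dots+f_m(x_m)$, where the $i$-th summand belongs to a family forbidding tangency of order $k_i$. It equals $1+\max\{1,(\sum 1/k_i)^{-1}\}$, and the $f_i$ need only be of class $C^{k_i}$. In the plane, this removes the smoothness hypothesis from Zahl's maximal theorem. For such planar families we also lower the exponent in his bound for broad tangency rectangles from $1+1/k$ to the optimal value $1+2/(k(k+1))$. The proofs use little beyond Taylor's formula and the chain rule for entropy.
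\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix positive integers $m,k_1,\dots,k_m$, and let $\phi(x)=\sum_{i=1}^m\phi_i(x_i)$, where $\phi_i\in C^{k_i}[0,1]$ and $\phi_i^{(k_i)}$ has no zeros. Let $\mathcal V$ be the set of polynomials $\sum_iP_i(x_i)$ with $\deg P_i<k_i$ and with coefficients bounded by a large constant depending on $\phi$. For $0<\delta<1/2$ and $a\in[1,2]$, put
\[
\mathcal M_\delta u(a)=\sup_{P\in\mathcal V}\frac1{2\delta}\int_{[0,1]^m}\int_{-\delta}^{\delta}|u(x,a\phi(x)+P(x)+y)|\,dy\,dx .
\]
When $m=1$, the choice $\phi(x)=x$ gives the Kakeya maximal function \cite{Co}, and $\phi(x)=x^2$ gives the parabolic counterpart of Wolff's circular maximal function \cite{KW,Wo}. In the parabolic case, Yang and Zhong \cite{YZ} arranged many tangencies so as to compress the $\delta$-thickened curves into area $O((\log\delta^{-1})^{-2})$. This article addresses the converse question of how much compression tangencies can cause.

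\subsection{Families forbidding tangency}
Let $j_0=0$ if $m=1$ and $j_0=1$ if $m\ge2$, and write
\[
\|q\|_i=\max_{j_0\le j\le k_i}\ \sup_{[0,1]^m}|\partial_i^jq|.
\]
Let $\mathcal F$ be a family of functions $f(x)=\sum_if_i(x_i)$ with $f_i\in C^{k_i}[0,1]$. We say that $\mathcal F$ has \emph{type} $(k_1,\dots,k_m)$, with constant $K\ge1$, if $|\partial_i^jf|\le K$ for $0\le j\le k_i$ and
\begin{equation}\label{eq:type}
\|f-g\|_i\le K\max_{j_0\le j\le k_i}|\partial_i^j(f-g)(x)|
\end{equation}
for all $f,g\in\mathcal F$, all $i$ and all $x\in[0,1]^m$. For $m=1$ and $k_1=k$, this is Zahl's condition that $\mathcal F$ forbid $k$-th order tangency \cite{Za}. The case $k=2$ is cinematic curvature in the form used in \cite{PYZ}.

Let $\Sigma_f(\delta)=\{(x,y):x\in[0,1]^m,\ |y-f(x)|\le\delta\}$. We consider finite sets $F\subset\mathcal F$ such that
\begin{equation}\label{eq:ball}
\#\{f\in F:\|f-g\|_i\le r\}\le Kr/\delta\qquad(g\in F,\ 1\le i\le m,\ r\ge\delta).
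\end{equation}

\subsection{Upper bounds}
In the plane the following is known. It extends the results for circles in \cite{Wo} and for smooth cinematic families in \cite{Za12}.

\begin{theorem}[Pramanik--Yang--Zahl \cite{PYZ}, Zahl \cite{Za}]\label{thm:known}
Let $m=1$, let $\mathcal F$ have type $k$, and let $F\subset\mathcal F$ obey \eqref{eq:ball}. If $k=2$, or if $\mathcal F$ is bounded in $C^\infty$, then
\[
\int\Big(\sum_{f\in F}1_{\Sigma_f(\delta)}\Big)^{1+1/k}\lesssim_\eps\delta^{-\eps}\,\delta\,\#F\qquad\text{for all }\eps>0.
\]
\end{theorem}

The proof for $k=2$ rests on a topological bound for lenses. The proof for general $k$ uses polynomial partitioning and, as pointed out in \cite{Za}, works only for smooth curves. Lifting to the linear Kakeya problem in higher dimensions \cite{Na} likewise depends on algebraic structure.

For $m\ge2$, sharp estimates for spheres and other surfaces of revolution are given in \cite{KW,CY}. There the tangencies are mild enough for C\'ordoba's $L^2$ argument. That argument loses a power of $\delta$ once $\sum1/k_i<1$, while applying Theorem \ref{thm:known} on coordinate slices reaches only $p\ge1+\min k_i$.

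We show that the correct exponent is governed by
\[
h=\max\Big\{1,\Big(\frac1{k_1}+\dots+\frac1{k_m}\Big)^{-1}\Big\},
\]
and that no derivatives are needed beyond those occurring in \eqref{eq:type}.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\mathcal F$ have type $(k_1,\dots,k_m)$, and let $F\subset\mathcal F$ obey \eqref{eq:ball}. Then for every $\eps>0$,
\[
\int_{\R^{m+1}}\Big(\sum_{f\in F}1_{\Sigma_f(\delta)}\Big)^{1+1/h}\lesssim\delta^{-\eps}\,\delta\,\#F .
\]
The implicit constant depends only on $\eps$, $K$ and the type.
\end{theorem}

\begin{corollary}\label{cor:operator}
The estimate $\|\mathcal M_\delta\|_{L^p(\R^{m+1})\to L^p([1,2])}\lesssim_\eps\delta^{-\eps}$ holds for all $\eps>0$ if and only if $p\ge1+h$. For every $p$, this norm is $\gtrsim(\log\delta^{-1})^{h/p}$.
\end{corollary}

For instance, the critical exponent is $11/5$ for $\phi=x_1^2+x_2^3$, and $1+k/m$ for $\phi=x_1^k+\dots+x_m^k$ with $k\ge m$.

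\subsection{A sharp tangency bound}
Let $m=1$. A \emph{rectangle} is a set
\[
R=\{(x,y):x\in I_R,\ |y-\psi(x)|\le\delta\},
\]
where $\psi$ is a function and $I_R\subset[0,1]$ is an interval of length $\delta^{1/k}$. We call $f$ \emph{tangent} to $R$ if its graph over $I_R$ lies in $R$.

The key estimate of \cite{Za} says that $n$ polynomial curves of low degree have at most $\delta^{-\eps}(n/\mu)^{1+1/k}$ incomparable rectangles that are $\mu$-rich and broad. The question of whether this exponent is sharp is raised there. For well-spaced circles, Maldague and Ortiz \cite{MO} improved on it by Fourier analysis. We determine the exponent for all families of type $k$.

\begin{theorem}\label{thm:tangency}
Let $\mathcal F$ have type $k$, let $F\subset\mathcal F$ have $n$ elements, and let $\alpha>0$. Let $\mathcal R$ be a finite set of rectangles. Suppose that each $R\in\mathcal R$ comes with a set $F(R)\subset F$ of at least $\mu\ge1$ functions tangent to $R$, and that:
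\begin{enumerate}
\item[(i)] if $R\ne R'$ and $F(R)\cap F(R')\ne\emptyset$, then $I_R\cap I_{R'}=\emptyset$;
\item[(ii)] $\#\{f\in F(R):\|f-g\|_1\le r\}\le Kr^\alpha\,\#F(R)$ for $g\in F$ and $r\ge\delta^\alpha$.
\end{enumerate}
Then for every $\eps>0$,
\[
\#\mathcal R\lesssim_{\eps,\alpha,K,k}\delta^{-\eps}\Big(\frac n\mu\Big)^{1+\frac2{k(k+1)}} .
\]
The exponent cannot be lowered.
\end{theorem}

Condition (i) follows from incomparability as defined in \cite{Za}, and (ii) is a broadness condition.

The method also gives a projection theorem for curves with the fewest derivatives for which the usual nondegeneracy condition makes sense.

\begin{theorem}\label{thm:projection}
Let $k\ge1$, and let $\gamma\in C^k([0,1];\R^{k+1})$ satisfy $\det(\gamma,\gamma',\dots,\gamma^{(k)})\ne0$ everywhere. If $E\subset\R^{k+1}$ is Borel and $0<\beta\le\min\{1,\dim E\}$, then
\[
\mathcal H^\beta\{x\in[0,1]:\dim(\gamma(x)\cdot E)<\beta\}=0 .
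\]
In particular, $\dim(\gamma(x)\cdot E)=\min\{1,\dim E\}$ for almost every $x$.
\end{theorem}

Here $\dim$ is Hausdorff dimension. The problem goes back to F\"assler and Orponen \cite{FO}. See \cite{KOV,PYZ} for $k=2$, and \cite{GGW,Za} for smooth curves in all dimensions.

\subsection{Outline of the article}
The idea is easiest to see for parabolas. The curves tangent to $f$ at a point $X$ have the form $f+c(x-X)^2$. If $c$ is known, the value of such a curve at a second point reveals $X$. Fixing $c$ to accuracy $\delta^\theta$ costs very little, and one such choice serves in every short window of scales. We therefore run this argument in each window and add the gains by the chain rule.

Section \ref{sec:cells} sets up the scales, Section \ref{sec:walk} treats one window, and Section \ref{sec:proofs} deduces the theorems. The Appendix contains the examples and some open problems. Our bounds retain a factor $\delta^{-\eps}$, so they do not settle the questions about logarithmic losses posed in \cite{YZ}.

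Several ingredients are borrowed. Summing entropy over scales is in the spirit of \cite{HS}, and the use of Lipschitz branching functions is in the spirit of \cite{KS}. Our walk along incidences resembles the method of refinements \cite{Ch}. The triangular system in Step 4 is a real-variable form of Linnik's lemma \cite{Li}.

\section{Cells adapted to a tangency}\label{sec:cells}

\subsection{Entropy exponents}
In this section and the next, $\delta$ runs through a sequence tending to $0$. All sets and random variables may depend on $\delta$, but $K$ and the type are fixed, and $k=\max k_i$. Limits and $o(1)$ terms refer to a fixed nonprincipal ultrafilter on the sequence. We write $A\lessapprox B$ if $A\le\delta^{-o(1)}B$, uniformly over all outcomes.

Put $L=\log_2\delta^{-1}$. Let $[y]_a$ denote $y$ rounded down to a multiple of $2^{-\lfloor aL\rfloor}\sim\delta^a$. For vectors, $[x]_\ba=([x_i]_{a_i})_i$.

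Every random variable takes finitely many values, and $\Ent$ is Shannon entropy in base $2$. Define
\[
\HH(U\mid V)=\lim L^{-1}\Ent(U\mid V),
\]
and define $\II(U;V\mid W)$ in the same way from conditional mutual information. These quantities satisfy the usual identities and inequalities, and we only subtract them when they are finite. We say that $V$ \emph{determines} $U$ if $\HH(U\mid V)=0$.

We use two standard facts.
\begin{enumerate}
\item[(E1)] Let $U$ take $\delta^{-O(1)}$ values. Suppose that, apart from an event of probability $o(1)$, the sample space is split into boundedly many events $A_r$, and that on $A_r$ each value of $V$ is compatible with $\lessapprox\delta^{-y_r}$ values of $U$. Then $\HH(U\mid V)\le\sum_ry_r\lim\PP(A_r)$.
\item[(E2)] Let $\PP'\le\Lambda\PP$ be two probability measures. If $\PP(U=u\mid V=v)\le1/M$ on the support of $\PP'$, then $\Ent(U\mid V)\ge\log_2(M/\Lambda)$ under $\PP'$. If $U,V$ are conditionally independent given $W$ under $\PP$, then their mutual information given $W$ is at most $\log_2\Lambda$ under $\PP'$.
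\end{enumerate}
For (E1), condition on which event occurs. For (E2), note that the relative entropy of $\PP'$ with respect to $\PP$ is at most $\log_2\Lambda$, and hence so is every conditional relative entropy.

\subsection{Regularisation}
A \emph{configuration} is a random triple $(f,X,Z)$ with $f\in\mathcal F$ and $X\in[0,1)^m$, such that $X$ is a function of $Z$, and the values of $f(X)$ compatible with any one value of $Z$ lie in an interval of length $2\delta$.

\begin{lemma}\label{lem:regular}
Given a configuration with law $\PP_0$, there is a random quadruple $(f,g,X,Z)$, with law $\PP$, having the following properties.
\begin{enumerate}
\item[(a)] $\PP$ is invariant under exchanging $f$ and $g$, the law of $(f,X,Z)$ is $\lessapprox\PP_0$, and $\II(f;g\mid Z)=0$.
\item[(b)] Put $T(\ba)=\HH([X]_\ba\mid f)$. For each $\ba\in[0,\infty)^m$, with probability $1-o(1)$, the observed value of $[X]_\ba$ has conditional probability $\delta^{T(\ba)+o(1)}$ given $f$.
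\item[(c)] With $q=g-f$, each of the quantities
\[
\frac{\log\|q\|_i}{\log\delta},\qquad\frac{\log|\partial_i^jq(X)|}{\log\delta}\quad(1\le j<k_i)
\]
converges uniformly to a constant in $[0,\infty]$.
\end{enumerate}
\end{lemma}

Counting dyadic boxes shows that, whenever $\ba\le\ba'$ coordinatewise,
\begin{equation}\label{eq:lip}
0\le T(\ba')-T(\ba)\le\sum_i(a_i'-a_i).
\end{equation}

\begin{proof}
Given countably many random variables with values in the compact space $[-\infty,\infty]$, cut that space into $N$ small intervals and pigeonhole the first $N$ variables. If $N\to\infty$ slowly, this produces an event of probability at least $N^{-N}=\delta^{o(1)}$ on which each variable converges uniformly to a constant.

Apply this to the variables $W_\ba=-L^{-1}\log_2\PP_0([X]_\ba\mid f)$ with $\ba$ rational, and condition on the resulting event. Next let $g$ be a copy of $f$ that is conditionally independent of $f$ given $Z$. Pigeonhole the quantities in (c), which are symmetric in $f$ and $g$, and condition again. This gives (c), and (a) follows from (E2).

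For any function $U$ of $(f,X)$, consider the ratio $\PP(U)/\PP_0(U)$ at the observed value of $U$. It is $\lessapprox1$, and it is below $\delta^\eps$ with $\PP$-probability at most $\delta^\eps$. So $W_\ba$ still converges in probability to a constant if it is defined using $\PP$ instead of $\PP_0$. Thus defined, it exceeds $\sum a_i+y$ with probability at most $\delta^y$, so its mean has the same limit. That limit is $T(\ba)$. This proves (b) for rational $\ba$, and the general case follows by monotonicity and \eqref{eq:lip}.
\end{proof}

From now on we work with $\PP$. Property (b) is used only through the next lemma.

\begin{lemma}\label{lem:separate}
Let $\ba\le\ba'$ and $\Delta=T(\ba')-T(\ba)>0$. On any extension of the probability space, let $V$ be a random variable that includes $(f,[X]_\ba)$. Let $A$ be an event on which each value of $V$ is compatible with $O(1)$ values of $[X]_{\ba'}$. Then
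\[
\lim\PP(A)\le1-\Delta^{-1}\HH([X]_{\ba'}\mid V).
\]
\end{lemma}

\begin{proof}
By (b), outside an event of probability $o(1)$, each value of $(f,[X]_\ba)$ is compatible with $\lessapprox\delta^{-\Delta}$ values of $[X]_{\ba'}$. Apply (E1) to $A$ and its complement.
\end{proof}

\subsection{The cells}
Let $b_i$ and $v_{ij}$, $1\le j<k_i$, be the respective limits in Lemma \ref{lem:regular}(c), each replaced by $1$ if it exceeds $1$. Set $v_{ik_i}=b_i$ and $b=\max_ib_i$. Since $v_{ij}\ge b_i$, the increasing concave function
\[
\Gamma_i(a)=\min_{1\le j\le k_i}(v_{ij}+ja)
\]
satisfies $\Gamma_i(0)=b_i$. For $s\in[b,1]$ define
\[
a_i(s)=\Gamma_i^{-1}(s)\in[0,1],\qquad e_{ij}(s)=\min_{j\le l\le k_i}\big(v_{il}+(l-j)a_i(s)\big).
\]
These are nondecreasing in $s$, and
\begin{equation}\label{eq:e}
e_{ij}(s)\ge s-ja_i(s).
\end{equation}
Away from finitely many breakpoints, the minimum in $\Gamma_i(a_i(s))$ is attained at a single index $J_i=J_i(s)$. This index is nonincreasing in $s$, and $a_i'(s)=1/J_i$.

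Write $\xi_s(x)=[x]_{\ba(s)}$. The level sets of $\xi_s$ are called \emph{$s$-boxes}. For a sum of one-variable functions $\psi$, consider the bounds
\begin{equation}\label{eq:small}
\|\psi\|_i\lessapprox\delta^{b_i},\qquad|\psi(x)|\lessapprox\delta^s,\qquad|\partial_i^j\psi(x)|\lessapprox\delta^{e_{ij}(s)}\quad(1\le j<k_i),
\end{equation}
for all $i$. By Taylor's formula in each variable, if they hold at one point of an $s$-box, then they hold throughout it. The difference $q=g-f$ satisfies them at $X$.

Let $B^\theta_i(f)=([\partial_i^jf(0)]_{b_i+\theta})_{j_0\le j\le k_i}$ and $B(f)=(B_i^0(f))_i$. By \eqref{eq:type}, the level sets of $B_i^\theta$ in $\mathcal F$ have diameter $O(\delta^{b_i+\theta})$ in $\|\cdot\|_i$. With $\xi=\xi_s(X)$, define the \emph{cell}
\[
C_s(f,X)=\Big(B(f),\ \xi,\ [f(\xi)]_s,\ \big([\partial_i^jf(\xi)]_{e_{ij}(s)}\big)_{i,\ 1\le j<k_i}\Big).
\]
Abbreviate $B=B(f)$ and $C_s=C_s(f,X)$, and put
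\[
G(s)=\II(f;C_s),\qquad t(s)=T(\ba(s)),\qquad D(s)=\sum_ia_i(s)-t(s).
\]
By \eqref{eq:lip}, both $t$ and $D$ are nonnegative, nondecreasing and Lipschitz.

\begin{lemma}\label{lem:chain}
For $b\le s\le s'\le1$,
\begin{equation}\label{eq:increment}
G(s')-G(s)=\HH(C_{s'}\mid C_s)-\big(t(s')-t(s)\big)\ge0 .
\end{equation}
Moreover, $Z$ determines $B$, and
\begin{equation}\label{eq:total}
\II(f;Z)\ge\HH(B)+\int_b^1G'(s)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
If two outcomes have the same $C_{s'}$, then the difference of their functions satisfies \eqref{eq:small} at the corner of the common $s'$-box, hence at the corner of the common $s$-box. So $C_{s'}$ determines $C_s$. As $G(s)=\HH(C_s)-t(s)$, this gives \eqref{eq:increment}.

Since $q$ satisfies \eqref{eq:small}, the pair $(g,X)$ determines $C_1$. Also $C_1$ is a function of $(f,Z)$. Therefore
\[
\HH(C_1\mid Z)=\II(C_1;g\mid Z)\le\II(f;g\mid Z)=0 .
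\]
It follows that $Z$ determines $B$ and that $\II(f;Z)\ge G(1)$. Finally, $G(b)\ge\HH(B)$ and $G$ is monotone.
\end{proof}

\section{Separation by following tangencies}\label{sec:walk}

All three theorems follow from \eqref{eq:total} and the next estimate.

\begin{proposition}\label{prop:local}
For almost every $s\in(b,1)$,
\begin{equation}\label{eq:local1}
G'(s)\ge1-hD'(s).
\end{equation}
If $m=1$, then with $J=J_1(s)$ we also have, almost everywhere,
\begin{equation}\label{eq:local2}
G'(s)\ge\frac{J(J+1)}2\,t'(s).
\end{equation}
\end{proposition}

The proof occupies this section. We may assume that $b<1$.

\subsection{Step 1: freezing the leading term}
For $\theta>0$, let $\omega$ be the random variable listing, for each $i$, the unordered pair $\{B_i^\theta(f),B_i^\theta(g)\}$ and the numbers
\[
\big[\,|\partial_i^jq(X)|\,\big]_{v_{ij}+\theta},\qquad1\le j<k_i .
\]
It is symmetric in $f$ and $g$. Given $f$, it takes $\lessapprox\delta^{-2mk\theta}$ values. Put
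\[
t_\theta(s)=\HH(\xi_s(X)\mid f,\omega).
\]
This function is Lipschitz, and $t(s)-t_\theta(s)=\II(\xi_s(X);\omega\mid f)$ is nondecreasing with values in $[0,2mk\theta]$. So $t'-t_\theta'$ is nonnegative and has integral at most $2mk\theta$. Restricting $\theta$ to the values $2^{-r}$, $r\ge1$, we conclude that
\begin{equation}\label{eq:theta}
t_\theta'(s)\to t'(s)\quad\text{as }\theta\to0,\text{ for almost every }s.
\end{equation}
Fix $s\in(b,1)$ which is not a breakpoint, at which $G$, $t$ and all the $t_\theta$ are differentiable, and at which \eqref{eq:theta} holds. Write $a_i=a_i(s)>0$ and $\xi=\xi_s(X)$, and fix $\theta$ for the moment.

Rescale the $s$-box containing $X$ to $[0,1)^m$, with coordinates $u$, and let $U$ be the image of $X$. Let $\tilde q$ be $\delta^{-s}q$ written in these coordinates.

\begin{lemma}\label{lem:normal}
There is $\kappa>0$ with the following property. To each value of $(\xi,\omega)$ one can assign continuous functions $w_i$ on $[0,1]$, with $1\lessapprox|w_i|\lessapprox1$, such that, writing
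\[
\Phi_{i,n}(U,u)=\int_{U_i}^{u_i}\frac{(u_i-r)^{n-1}}{(n-1)!}\,w_i(r)\,dr,
\]
every outcome satisfies, for suitable signs $\sigma_i$ and all $u\in[0,1]^m$,
\begin{align}
\tilde q(u)&=\sum_i\sigma_i\Phi_{i,J_i}(U,u)+O(\delta^\kappa),\label{eq:value}\\
\partial_i^j\tilde q(u)&=\sigma_i\Phi_{i,J_i-j}(U,u)+O(\delta^\kappa)\qquad(1\le j<J_i).\label{eq:derivative}
\end{align}
\end{lemma}

\begin{proof}
Expand $\tilde q$ at $U$, with integral remainder of order $J_i$ in the $i$-th variable. We have $|\tilde q(U)|\le2\delta^{1-s}$ and $|\partial_i^j\tilde q(U)|\lessapprox\delta^{v_{ij}+ja_i-s}$ for $1\le j<J_i$. All these exponents are positive. It remains to show that $\partial_i^{J_i}\tilde q$ has modulus $\delta^{o(1)}$ everywhere, and that $(\xi,\omega)$ specifies it up to sign and up to a positive power of $\delta$. We may then take $w_i=\partial_i^{J_i}\tilde q$ for any one outcome with the given $(\xi,\omega)$.

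Suppose that $J_i<k_i$. Since $v_{il}+la_i>s$ for $l>J_i$, the function $\partial_i^{J_i}\tilde q$ is constant up to a positive power of $\delta$. Its modulus at $U$ is $\delta^{o(1)}$, because $v_{iJ_i}+J_ia_i=s<1$, and $\omega$ specifies that modulus to within $O(\delta^\theta)$.

Suppose that $J_i=k_i$. Then $s>b_i$, and $e_{ij}(s)>b_i$ for $j<k_i$ by \eqref{eq:e}. By \eqref{eq:small}, on the $s$-box all terms with $j<k_i$ on the right of \eqref{eq:type} are much smaller than $\|q\|_i=\delta^{b_i+o(1)}$. Hence $|\partial_i^{k_i}q|\sim\|q\|_i$ there. Also $\omega$ specifies the function $\partial_i^{k_i}q$ up to sign and up to $O(\delta^{b_i+\theta})$. Rescaling gives both assertions.
\end{proof}

\subsection{Step 2: the walk}
Let $\eta\in(0,\kappa)$ be so small that $[s,s+k\eta]\subset(b,1)$ contains no breakpoint. Let $N\le k$. We define a walk of $N$ moves, during which $\xi$ and $\omega$ stay fixed.

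Start from $\mathcal P_0=(f^0,\xi,\omega)$, distributed as $(f,\xi,\omega)$. Given $\mathcal P_{l-1}$, draw $(X^l,f^l)$ from the conditional law of $(X,g)$ given $f=f^{l-1}$ and the values of $\xi,\omega$. Set $\mathcal P_l=(\mathcal P_{l-1},X^l,f^l)$. By symmetry, every $(f^{l-1},f^l,X^l)$ has the law of $(f,g,X)$. In particular,
\begin{equation}\label{eq:fresh}
\HH(\xi_{s'}(X^l)\mid\mathcal P_{l-1})=t_\theta(s')-t_\theta(s)\qquad(s\le s'\le1).
\end{equation}
Finally, given $\mathcal P_N$, draw $X'$ from the conditional law of $X$ given $f=f^N$ and the value of $\xi$, this time ignoring $\omega$. Put $C'=C_{s+\eta}(f^N,X')$.

The pair $(f^N,X')$ has the law of $(f,X)$. Each $f^l-f^{l-1}$ satisfies \eqref{eq:small} on the $s$-box, so $\mathcal P_0$ determines $C_s(f^N,X')$. Moreover $\HH(C'\mid\mathcal P_N)=t(s+\eta)-t(s)$. Hence \eqref{eq:increment} and the chain rule give
\begin{equation}\label{eq:walk}
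\begin{split}
G(s+\eta)-G(s)&\ge\HH(C'\mid\mathcal P_0)-\HH(C'\mid\mathcal P_N)
=\sum_{l=1}^N\II(\mathcal P_l;C'\mid\mathcal P_{l-1})\\
&\ge\sum_{l=1}^N\Big(\HH(Y_l\mid\mathcal P_{l-1})-\HH(Y_l\mid\mathcal P_{l-1},C')\Big),
\end{split}
\end{equation}
where $Y_l$ is any function of $X^l$.

Let $U^l$ be the rescaled position of $X^l$. From now on, $u$ is the rescaled position of the corner $\xi_{s+\eta}(X')$, which is recorded in $C'$. By \eqref{eq:e}, the pair $(\mathcal P_{l-1},C')$ specifies the rescaled difference $f^N-f^{l-1}$ at $u$ with the following errors:
\begin{equation}\label{eq:accuracy}
O(\delta^\eta)\text{ for its value},\qquad O(\delta^{(1-j/J_i)\eta})\text{ for its derivative }\partial_i^j,\ 1\le j<J_i .
\end{equation}

\subsection{Step 3: one move}
We prove \eqref{eq:local1} by taking $N=1$. Order the variables so that $J_1=\min_iJ_i$. We say that $U_i^1$ is \emph{known to depth $y$} if the data under discussion determine $[X^1_i]_{a_i+y}$. We claim that, for small $\eta$, given $(\mathcal P_0,C')$:
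\begin{enumerate}
\item[(A)] each $U^1_i$ is known to depth $(1-1/J_i)\eta$;
\item[(B)] if $U^1_2,\dots,U^1_m$ are also given to some depth $y\le\eta$, then $U^1_1$ is known to depth $y$.
\end{enumerate}

Fix $i$, and let $\mathbf e_i$ be the $i$-th basis vector. If $T(\ba+\tau\mathbf e_i)=T(\ba)$ for some $\tau>0$, then for $\eta\le\tau$ the variable $U_i^1$ is known to depth $\eta$ from $\mathcal P_0$ alone. There is then nothing to prove for this $i$.

Otherwise, let $0<\tau<\eta/k$. On the event $|U^1_i-u_i|<\delta^\tau$, each value of $\mathcal P_1$ is compatible with $O(1)$ values of $[X']_{\ba+\tau\mathbf e_i}$. By the way $X'$ was drawn, Lemma \ref{lem:separate} shows that this event has probability $o(1)$.

On each of the two intervals where $|U_i-u_i|\ge\delta^\tau$, the function $\Phi_{i,n}(U,u)$ is monotone in $U_i$, with derivative $\gtrapprox\delta^{k\tau}$ in modulus. So its value to within $\delta^{y-o(1)}$ leaves $\lessapprox\delta^{-k\tau}$ choices for $[X_i^1]_{a_i+y}$. By (E1), and since $\tau$ is arbitrary, $U_i^1$ is then known to depth $y$. Now (A), which is trivial if $J_i=1$, follows from \eqref{eq:derivative} with $j=1$ and \eqref{eq:accuracy}. For (B), the additional data specify the terms with $i\ge2$ in \eqref{eq:value} to within $\delta^{y-o(1)}$, up to the $O(1)$ choices of signs. They therefore specify the first term as well. This proves the claim.

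Put $h_s=(\sum_i1/J_i)^{-1}\le h$, so that $t'(s)=1/h_s-D'(s)$.

Suppose first that $J_1\ge2$. For $i\ge2$,
\[
\frac{J_1}{h_s}\ge1+\frac2{J_i}\ge\frac{J_i}{J_i-1}.
\]
By (A) and (B), every $U^1_i$ is therefore known to depth $h_s\eta/J_1\ge h_s\eta/J_i$. So $(\mathcal P_0,C')$ determines $Y_1=\xi_{s+h_s\eta}(X^1)$. By \eqref{eq:walk} and \eqref{eq:fresh},
\[
G(s+\eta)-G(s)\ge t_\theta(s+h_s\eta)-t_\theta(s).
\]
Divide by $\eta$, let $\eta\to0$, and then let $\theta\to0$. We obtain $G'\ge h_st'=1-h_sD'$.

Suppose next that $J_1=1$, and take $Y_1=\xi_{s+\eta}(X^1)$. By (A), specifying $U^1_2,\dots,U^1_m$ to depth $\eta$ requires additional entropy at most $\eta\sum_{i\ge2}1/J_i$. By (B), this determines $Y_1$. In the same way as before, we obtain
\[
G'\ge t'-\sum_{i\ge2}1/J_i=1-D'.
\]
Since $D'\ge0$, both cases give \eqref{eq:local1}.

\subsection{Step 4: $J$ moves}
Now let $m=1$ and drop the index $i$. To prove \eqref{eq:local2} we may assume that $t'(s)>0$. Take $N=J$ and $Y_l=\xi_{s+l\eta}(X^l)$, so that $Y_l$ records $U^l$ at scale $\delta^{l\eta/J}$.

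For $0<\tau<\eta/k$, let $A$ be the event that two of the points $U^1,\dots,U^J,u$ are within $\delta^\tau$ of each other. For each pair, apply Lemma \ref{lem:separate} to the point drawn later, with $V$ the preceding history. By \eqref{eq:fresh},
\[
\lim\PP(A)\le k^2\pi(\tau),\qquad\pi(\tau)=1-\frac{t_\theta(s+J\tau)-t_\theta(s)}{t(s+J\tau)-t(s)} .
\]

Fix $l$, a value of $(\mathcal P_{l-1},C')$, and the signs $\sigma^p$ that Lemma \ref{lem:normal} attaches to the moves. By that lemma and \eqref{eq:accuracy}, the $J-l+1$ quantities
\begin{equation}\label{eq:system}
\sum_{p=l}^J\sigma^p\,\Phi_n(U^p,u),\qquad n=l,\dots,J,
\end{equation}
are specified to within $O(\delta^{l\eta/J})$. We count the possible vectors $(U^l,\dots,U^J)$ outside $A$.

Divide $[0,1]^{J-l+1}$ into $O(\delta^{-k\tau})$ cubes of side at most $\delta^\tau/10$, and take two possible vectors in one cube. The difference of their values in \eqref{eq:system} is a square matrix applied to the difference of the vectors. Up to a sign depending on $p$, the $(n,p)$ entry of this matrix is the mean of $(u-r)^{n-1}w(r)/(n-1)!$ as $r$ runs between the two values of $U^p$. By multilinearity, its determinant is a nonzero constant times a mean of
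\[
\prod_{p=l}^Jw(r_p)(u-r_p)^{l-1}\prod_{l\le p<p'\le J}(r_p-r_{p'}).
\]
On the cube this expression has constant sign and modulus $\gtrapprox\delta^{k^2\tau}$. The entries of the matrix are $\lessapprox1$. So the two vectors are at distance $\lessapprox\delta^{l\eta/J-k^2\tau}$.

Outside $A$, this leaves $\lessapprox\delta^{-2k^2\tau}$ values of $Y_l$. On $A$ there are at most $O(\delta^{-\eta})$ values. By (E1),
\[
\HH(Y_l\mid\mathcal P_{l-1},C')\le2k^2\tau+k^2\pi(\tau)\eta .
\]
Insert this and \eqref{eq:fresh} into \eqref{eq:walk}, and let $\tau\to0$. The result is
\[
G(s+\eta)-G(s)\ge\sum_{l=1}^J\big(t_\theta(s+l\eta)-t_\theta(s)\big)-k^3\eta\Big(1-\frac{t'_\theta(s)}{t'(s)}\Big).
\]
Divide by $\eta$, let $\eta\to0$, and then let $\theta\to0$ using \eqref{eq:theta}. This gives \eqref{eq:local2} and completes the proof of Proposition \ref{prop:local}. \qed

\section{Proofs of the theorems}\label{sec:proofs}

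\subsection{The maximal estimate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $f$ uniformly from $F$ and, independently, $X$ uniformly from $2^{-\lfloor L\rfloor}\Z^m\cap[0,1)^m$. Let $Z=(X,[f(X)]_1)$, and let $M(z)$ be the number of $f\in F$ that can produce the value $z$. By \eqref{eq:ball}, $M\le\#F\lesssim\delta^{-1}$. Since the functions are uniformly Lipschitz,
\[
\int\Big(\sum_{f\in F}1_{\Sigma_f(\delta)}\Big)^{1+1/h}\lesssim\delta^{m+1}\sum_zM(z)^{1+1/h}\sim\delta\,\#F\cdot\mathbb E\,M(Z)^{1/h}.
\]
If the theorem fails, there are $\eps>0$ and a sequence of examples with $\delta\to0$ and $\mathbb E\,M(Z)^{1/h}\ge\delta^{-\eps}$. By dyadic pigeonholing, there are $\mu,\lambda\ge0$ with $\mu/h-\lambda\ge\eps$, and an event of probability $\delta^{\lambda+o(1)}$ on which $M(Z)=\delta^{-\mu+o(1)}$.

Condition on this event, which depends only on $Z$, and apply Lemma \ref{lem:regular}. By (E2),
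\[
\HH(f\mid Z)\ge\mu,\qquad T(1,\dots,1)\ge m-\lambda .
\]
The second inequality and \eqref{eq:lip} give $D(1)\le\lambda$. Using \eqref{eq:ball} for an index $i$ with $b_i=b$, we have $\HH(f\mid B)\le1-b$. Therefore \eqref{eq:total} and \eqref{eq:local1} yield
\[
\mu\le\HH(f)-\II(f;Z)\le\HH(f\mid B)-\int_b^1\big(1-hD'(s)\big)\,ds\le hD(1)\le h\lambda .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:operator}]
The lower bounds are proved in the Appendix.

The functions $a\phi+P$ form a family of type $(k_1,\dots,k_m)$. Indeed, for a difference $q=c\phi+P$, the number $\partial_i^{k_i}q(x)$ has modulus $\sim|c|$. Together with the lower derivatives at $x$, it controls $\|P\|_i$, and hence $\|q\|_i$. Since $\|q\|_i\gtrsim|c|$, any subfamily with $\delta$-separated values of $a$ obeys \eqref{eq:ball}.

Let $p=1+h$ and $\|u\|_p=1$. Choose a maximal $\delta$-separated subset of $\{\mathcal M_\delta u>\Lambda\}$, and for each of its points choose a graph on which the average exceeds $\Lambda$. Call this family $F$. H\"older's inequality and Theorem \ref{thm:main} give
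\[
\Lambda\,\delta\#F\lesssim(\delta^{-\eps}\,\delta\#F)^{1-1/p}.
\]
Thus $|\{\mathcal M_\delta u>\Lambda\}|\lesssim\delta^{-\eps}\Lambda^{-p}$. As $\mathcal M_\delta u\le\delta^{-1/p}$, integration in $\Lambda$ loses only a logarithm. Larger $p$ follow by interpolation with $L^\infty$.
\end{proof}

\subsection{The tangency bound}

\begin{proof}[Proof of Theorem \ref{thm:tangency}]
Sharpness is shown in the Appendix. By (i), $\mu\,\#\mathcal R\le\delta^{-1/k}n$, so a failure of the estimate would give a sequence of counterexamples with $\delta\to0$ and $\eps$ fixed.

Choose $(f,R)$ uniformly among the pairs with $f\in F(R)$. Let $Z=R$, let $X$ be the left endpoint of $I_R$, and apply Lemma \ref{lem:regular}. By (ii) and (E2), $\HH(B\mid Z)\ge\alpha\min\{b,\alpha\}$. Since $Z$ determines $B$, we must have $b=0$.

On $I_R$ we have $|q|\le2\delta$ and $|q^{(k)}|\le2K$. Comparing $q$ with its Taylor polynomial of degree $k-1$ gives $|q^{(j)}(X)|\lesssim\delta^{1-j/k}$. Hence $v_{1j}\ge1-j/k$, so that $a_1(s)=s/k$ and $J=k$ on $(0,1)$. By \eqref{eq:total} and \eqref{eq:local2},
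\[
\II(f;R)\ge\frac{k(k+1)}2\,T(1/k)=\frac{k(k+1)}2\,\HH(R\mid f).
\]
The equality holds because, by (i), the pair $(f,[X]_{1/k})$ leaves $O(1)$ choices for $R$.

On the other hand, $\Ent(f)\le\log_2n$, and (E2) gives
\[
\Ent(f\mid R)\ge\log_2\mu-o(L),\qquad\Ent(f,R)\ge\log_2(\mu\,\#\mathcal R)-o(L).
\]
Combining these inequalities, we find
\[
\log_2\frac n\mu\ge\frac{k(k+1)}2\log_2\frac{\mu\,\#\mathcal R}n-o(L).
\]
This contradicts the choice of the counterexamples.
\end{proof}

\subsection{Projections}

\begin{proof}[Proof of Theorem \ref{thm:projection}]
Let $0<\sigma<\beta$. By Frostman's lemma, some compact $E_\sigma\subset E$ carries a probability measure $\mu$ giving mass $O(r^\sigma)$ to balls of radius $r$. Let $\nu$ be any probability measure on $[0,1]$ with the same property. We show that $\dim(\gamma(x)\cdot E_\sigma)\ge\sigma$ for $\nu$-almost every $x$. By Frostman's lemma again, the Borel set where this inequality fails is then $\mathcal H^\sigma$-null. Taking a sequence $\sigma\uparrow\beta$ will finish the proof.

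The functions $\gamma(\cdot)\cdot z$, with $z$ in a bounded set, form a family of type $k$. Draw $(z,x)$ from $\mu\times\nu$. Let $f$ be the function attached to $[z]_{(1,\dots,1)}$, let $X=[x]_1$, and let $Z=(X,[f(X)]_1)$. Write $p(Z)$ for the conditional probability of the observed value of $Z$ given $X$.

Fix $\eps\in(0,\sigma)$. We claim that for some $c>0$ and all small $\delta$,
\begin{equation}\label{eq:heavy}
\PP\big(p(Z)\ge\delta^{\sigma-\eps}\big)\le\delta^c .
\end{equation}
If not, this event has probability $\delta^{o(1)}$ along a sequence. Condition on it and apply Lemma \ref{lem:regular}. By (E2), we have $\II(f;X)=0$, $\HH(B)\ge\sigma b$, and $T(a)\ge\sigma a$ for $a\le1$. In particular,
\[
\II(f;Z)\le\HH(Z\mid X)\le\sigma-\eps .
\]
Since $J$ is nonincreasing, each set $\{J\ge j\}$ is, up to finitely many points, an initial interval $(b,s_j)$. Also $a_1(b)=0$. By \eqref{eq:local2},
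\[
\int_b^1G'\ge\int_b^1Jt'=\sum_{j=1}^kT(a_1(s_j))\ge\sigma\sum_{j=1}^ka_1(s_j)=\sigma\int_b^1Ja_1'=\sigma(1-b).
\]
So \eqref{eq:total} gives $\II(f;Z)\ge\sigma$, a contradiction. This proves \eqref{eq:heavy}.

The quantity $\mu\{z':|\gamma(x)\cdot(z'-z)|\le\delta\}$ is at most the sum of $p$ over $O(1)$ values adjacent to $Z$, with the same $X$. The ratio of this sum to $p(Z)$ has bounded expectation. Hence the quantity is at most $\delta^{\sigma-2\eps}$, except with probability $O(\delta^c+\delta^\eps)$. Now apply the Borel--Cantelli lemma to dyadic $\delta$, followed by the mass distribution principle, and let $\eps\to0$.
\end{proof}

\section{Appendix}

\subsection{Lower bounds for $\mathcal M_\delta$}
If $\sum1/k_i\le1$, let $Q_\zeta$, for $\zeta\in[0,1]^m$, be obtained from $\phi$ by subtracting from each $\phi_i$ its Taylor polynomial of degree $k_i-1$ at $\zeta_i$. Then
\[
|Q_\zeta(x)|\lesssim\sum_i|x_i-\zeta_i|^{k_i}.
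\]
If $\sum1/k_i>1$, let $Q_\zeta=\phi-\zeta$, for $\zeta$ in the range of $\phi$.

In either case, some $Q_\zeta$ is $O(\delta)$ on a set $S$ of measure $\sim\delta^{1/h}$. Test $\mathcal M_\delta$ on the indicator of $S\times[-C\delta,C\delta]$, using the graphs of $aQ_\zeta$. This gives
\[
\|\mathcal M_\delta\|_{L^p\to L^p}\gtrsim\delta^{\frac1h-\frac1p(1+\frac1h)},
\]
which is a negative power of $\delta$ when $p<1+h$.

For the logarithmic bound we use Keich's binary construction \cite{Ke}, with moving points of tangency as in \cite{KW,YZ}. See \cite{CY} and its references for related constructions in higher dimensions.

Let $N=\lceil L/2\rceil$. In the first case, divide $[0,1]^m$ into at most $N$ congruent boxes, $\lfloor N^{h/k_i}\rfloor$ in the $i$-th direction. List their centres $\zeta^1,\zeta^2,\dots$ so that consecutive boxes are adjacent. In the second case, divide the range of $\phi$ into $N$ equal intervals and list their centres in order. Extend the list indefinitely by repeating its last entry. For every $x$ there is then $j\le N$ such that
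\[
|Q_{\zeta^l}(x)|\lesssim(1+l-j)^kN^{-h}\qquad(l\ge j).
\]
To $a=1+\sum_{l\ge1}d_l2^{-l}$, with $d_l\in\{0,1\}$, attach the function
\[
f_a=\phi+\sum_{l\ge1}d_l2^{-l}Q_{\zeta^l}\in a\phi+\mathcal V .
\]
The values $f_a(x)$ lie in $2^{j-1}$ intervals of length $O(2^{-j}N^{-h})$. So $\bigcup_a\Sigma_{f_a}(\delta)$ has measure $O(N^{-h}+2^N\delta)=O(L^{-h})$. Testing on its indicator completes the proof of Corollary \ref{cor:operator}.

\subsection{Sharpness of the tangency bound}
Let $\rho=\delta^{1/k}$. Let $F$ consist of the polynomials of degree at most $k$ with coefficients in $\frac{\delta}{2k+2}\Z\cap[-C,C]$, where $C=C(k)$ is large. For
\[
x_0\in2\rho\Z\cap[0,\tfrac12],\qquad c_j\in2\rho^{k-j}\Z\cap[0,1]\quad(j<k),\qquad c_k=0,
\]
let $R$ be the rectangle around $\sum_jc_j(x-x_0)^j$ over $[x_0,x_0+\rho]$. Let $F(R)$ consist of those $f\in F$ whose $j$-th Taylor coefficient at $x_0$ is within $\rho^{k-j}/(k+1)$ of $c_j$ for all $j\le k$. Condition (i) is clear.

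Choosing the coefficients from the highest degree downwards shows that $\#F(R)\sim n\rho^{k(k+1)/2}$. It also shows that all admissible leading coefficients occur comparably often, so (ii) holds with $\alpha=1$. Thus we may take $\mu\sim n\rho^{k(k+1)/2}$, and
\[
\#\mathcal R\sim\rho^{-1-k(k+1)/2}\sim(n/\mu)^{1+\frac2{k(k+1)}} .
\]

\subsection{Open problems}
\begin{enumerate}
\item Is the norm of $\mathcal M_\delta$ on $L^{1+h}$ comparable to $(\log\delta^{-1})^{h/(1+h)}$ for every type? This extends a question of \cite{YZ}. Our limiting argument cannot detect logarithmic factors.
\item Let $\phi$ be any polynomial, and let $\mathcal V$ be a ball in any finite-dimensional space $V$ of polynomials containing the constants. Suppose that $h\ge1$ and that $|\{x\in[0,1]^m:|Q(x)|\le r\}|\lesssim r^{1/h}$ uniformly for $Q\in\phi+V$. Is $\mathcal M_\delta$ bounded on $L^{1+h}$ up to $\delta^{-\eps}$? When mixed terms are present, the boxes adapted to a tangency can rotate and bend, and Step 1 does not freeze their shapes.
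\end{enumerate}

\end{document}
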